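# Adiabatic expansion of the metric to all orders and the Burke problem for an inspiral into a Schwarzschild black hole

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mino argued that, in a suitable gauge, the second-order metric perturbation of a radiating binary does not grow in time. He assumed that the Green function maps bounded sources to bounded fields, and he left the higher orders open. We treat every order, without this assumption, for a point mass on a quasicircular inspiral into a Schwarzschild black hole. We construct adiabatic metrics that solve the nonlinear vacuum equations outside the particle to any prescribed power of the mass ratio. The estimates are uniform over the radiation reaction time, from inside the horizon out to null infinity. They include the growth of the black hole and the accumulation of gravitational memory.

## 1. Introduction

The motion of a small body around a black hole is computed by expanding the metric in the mass ratio $\epsilon$. The leading correction to geodesic motion is the gravitational self-force [2]. Its effect accumulates, and the orbit changes appreciably in the radiation reaction time, which is of order $1/\epsilon$. An expansion is useful for predicting waveforms only if each order remains smaller than the preceding one for that long.

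Mino [1] called this the Burke problem. He let the metric depend on time through the evolving orbital parameters, and he added a Lorenz gauge fixing term to the field equation. He found that the second-order sources then contain no term proportional to the elapsed time. As he noted, the argument stops at second order, and it assumes that a bounded source never produces a growing field.

That assumption fails on a black hole background. A steady flux through the horizon makes the mass perturbation grow linearly. The Lorenz gauge operator also has linearly growing gauge modes [3,4]. In addition, the slowly varying part of the second-order source falls off only as $r^{-2}$, which causes an infrared divergence [5].

These effects are now understood at second order. The two-timescale method [6] has been applied to the field equations [7], waveforms have been computed with it [8], and the far zone and memory have been analyzed [5,9]. At arbitrary order, Pound constructed the field near the small body [10]. Hintz glued a small black hole along a geodesic, first to all orders and then exactly [11]. His results hold for times of order unity, and he points out that they do not cover inspirals. To our knowledge, it has not been shown that the expansion of an asymptotically flat inspiral exists at every order over the radiation reaction time.

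In this paper we show this for quasicircular orbits in Schwarzschild spacetime. Several ingredients come from earlier work:

- The ansatz and the slicing are essentially those of Ref. [7].
- Removing errors order by order with the Bianchi identity, and extending them across the worldline as distributions, follows Refs. [10,11].
- Our inverse of the divergence is a version of the Bondi hierarchy, similar to the corrector of Ref. [12].
- The separate treatment of the lowest multipoles is classical [13].
- The resolvent estimates are those of Häfner, Hintz and Vasy [4].

The new elements are a bound for slowly varying sources that is uniform out to infinity, and an iteration that closes even though such sources cost one power of $\epsilon$.

In §2 we set up the ansatz, and in §3 we state the result. In §4 we choose the gauge and solve the linear problem. In §5 we find the conditions imposed by the particle. In §6 we carry out the expansion to all orders, and §7 discusses the scope of the result.

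## 2. Adiabatic ansatz

### Background and orbit

We set $G=c=M=1$, so that the particle has mass $\epsilon$. On $r\ge1$ the background is
$$
g=-f\,d\tau^2-2\zeta\,d\tau\,dr+\frac{1-\zeta^2}{f}\,dr^2+r^2(d\theta^2+\sin^2\theta\,d\varphi^2),\qquad f=1-\frac2r. \tag{2.1}
$$
We fix a compact range of orbital radii $r_0>6$, and radii $3<r_1<r_2<R$ such that this range lies in $(r_1,r_2)$. The smooth function $\zeta(r)\in[-1,1]$ equals $-1$ for $r\le3$, $0$ on $[r_1,r_2]$, and $1$ for $r\ge R$. Thus $\tau$ is advanced time near the horizon, Schwarzschild time near the orbit, and retarded time at large $r$.

With a bar for trace reversal, the linearized Einstein tensor is
$$
\delta G(h)=Lh+\Lambda Z(h),\qquad Z^\nu=\nabla_\mu\bar h^{\mu\nu}, \tag{2.2}
$$
$$
(Lh)^{\mu\nu}=-\tfrac12\Box\bar h^{\mu\nu}-R^\mu{}_\alpha{}^\nu{}_\beta\bar h^{\alpha\beta},\qquad
(\Lambda Z)^{\mu\nu}=\nabla^{(\mu}Z^{\nu)}-\tfrac12g^{\mu\nu}\nabla_\alpha Z^\alpha .
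$$
These operators satisfy $\operatorname{div}\Lambda=\frac12\Box$ and $\operatorname{div}L=-\frac12\Box Z$.

Let $T$ be the stress-energy tensor of a unit mass on the equatorial circular geodesic of frequency $\Omega=r_0^{-3/2}$. For $X=\partial_\tau,\partial_\varphi$ let $p_X=u_\nu X^\nu$, where $u$ is the four-velocity. Then $dp_\tau=-\Omega\,dp_\varphi$, $\;dp_\varphi/dr_0>0$, and $p_\tau+\Omega p_\varphi\ne0$.

Let $\Gamma_\varphi(\Omega)$ be the usual first-order angular momentum flux of this orbit, summed over infinity and the horizon, and put $\Gamma_\tau=-\Omega\Gamma_\varphi$. The flux is a sum of squares of Regge–Wheeler–Zerilli amplitudes [14]. It is strictly positive, since otherwise the $l=m=2$ Zerilli function would vanish on both sides of the orbit although its source is nonzero.

We fix a solution $\Omega(\sigma)$ of the adiabatic equation
$$
\frac{dp_X}{d\sigma}=-\Gamma_X,\qquad \sigma_-\le\sigma\le\sigma_+,\quad \sigma_-<0<\sigma_+, \tag{2.3}
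$$
that stays in the chosen range of radii.

### Time dependence

The slow time $\sigma$ and the phase $\psi$ obey
$$
\frac{d\sigma}{d\tau}=\epsilon w(\sigma),\qquad \frac{d\psi}{d\tau}=\Omega(\sigma). \tag{2.4}
$$
The function $w$ is close to 1 and will contain all the post-adiabatic corrections. Every field depends on $\tau$ only through $\sigma$ and $\varphi-\psi$, so that as Lie derivatives
$$
\partial_\tau=\epsilon w\,\partial_\sigma-\Omega\,\partial_\varphi . \tag{2.5}
$$
All fields are symmetric under equatorial reflection and vanish near $\sigma_-$ and before it. We write $F^{\rm ax}$ for the average of $F$ over rotations about the axis, and $F^{\rm osc}=F-F^{\rm ax}$.

Dropping $\epsilon w\partial_\sigma$ from an operator gives its *frozen* version, marked by a subscript 0. It acts at each $\sigma$ separately, on fields invariant under $\xi=\partial_\tau+\Omega\partial_\varphi$.

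### Orders of magnitude

We use components in the basis $d(\tau+r),dx^i$, rotated with the orbit. The statement $F=O(\epsilon^nr^{-p})$ means that, for every $\delta>0$, these components are bounded by $C\epsilon^{n-\delta}r^{-p+\delta}$. The same bound must hold after any number of derivatives $\partial_\sigma$, $r\partial_r$ and rotation generators. The constants depend on $\delta$ and on the number of derivatives, but not on $\epsilon$ or $\sigma$. Every $O(\epsilon^n)$ below has this meaning, so logarithms are allowed.

Let $\mathcal O$ denote any operator built from $r\partial_r$ and rotations with coefficients $O(1)$. For $r\ge R$ the metric is the flat one plus $(2/r)d\tau^2$, and its Christoffel symbols are $O(r^{-2})$. Hence
$$
\nabla=d\tau\otimes\partial_\tau+r^{-1}\mathcal O,\qquad
Lh=r^{-1}\partial_r(r\,\partial_\tau\bar h)+r^{-2}(\mathcal O\partial_\tau h+\mathcal Oh), \tag{2.6}
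$$
and therefore
$$
\operatorname{div}F=\partial_\tau F^{\tau\nu}+r^{-1}\mathcal OF,\qquad
\delta G(h)=\mathcal O\,\partial_\tau^2\bar h^{\tau\nu}+r^{-1}\mathcal O\partial_\tau h+r^{-2}\mathcal Oh. \tag{2.7}
$$

Near the worldline $\gamma$ we use $y=(r-r_0(\sigma),\,\theta-\pi/2,\,\varphi-\psi)$ and $\rho=|y|$. We fix a tube of small radius around $\gamma$, lying inside $r_1<r<r_2$, in which $\xi$ is timelike.

Let $\mathcal P^p$ be the distributions supported in the tube whose Fourier transform in $y$ is a symbol of order $p-3+\delta$ for every $\delta>0$, together with all $\sigma$ derivatives at fixed $y$. We use four standard facts about these conormal distributions [15], for integers $p\ge1$.

- Their derivatives of order $k$ are bounded by $C\rho^{-p-k-\delta}$.
- A function on $y\ne0$ with these bounds extends to an element of $\mathcal P^p$. One subtracts from the test function its Taylor polynomial of degree $p-3$.
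- The derivative $\partial^\alpha\delta^3(y)$ lies in $\mathcal P^{|\alpha|+3}$.
- A pseudodifferential operator of order $k$ maps $\mathcal P^p$ into $\mathcal P^{p+k}$.

We need three classes of tensors. Each element is a smooth part plus a finite sum of singular parts with $j\ge n$, and the singular parts may also lose a factor $\epsilon^{-\delta}$.

| Class | Smooth part | Singular parts |
|---|---|---|
| metric perturbations $\mathcal H_n$ | $O(\epsilon^nr^{-1})$ | $\epsilon^j\mathcal P^j$ |
| sources $\mathcal E_n$ | $O(\epsilon^nr^{-2})$ | $\epsilon^j\mathcal P^{j+2}$ |
| divergences $\mathcal D_n$ | $O(\epsilon^nr^{-3})$ | $\epsilon^j\mathcal P^{j+3}$ |

For $h\in\mathcal H_n$ we also require, at large $r$,
$$
\epsilon\,\partial_\sigma\bar h^{\tau\nu}=O(\epsilon^nr^{-2}),\qquad \partial_\varphi\bar h^{\tau\nu}=O(\epsilon^nr^{-2}). \tag{2.8}
$$
A function defined only off $\gamma$ is said to belong to a class if it has an extension in that class.

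Off $\gamma$ we measure the error in the Einstein equation by
$$
E(h)=\left(\frac{\det(g+h)}{\det g}\right)^{3}G(g+h)=\delta G(h)+N(h). \tag{2.9}
$$
This is a polynomial in $h$ and its derivatives. Each monomial of $N$ is at least quadratic and contains two derivatives or a background curvature. The following rules hold for $h\in\mathcal H_1$ and $w=1+O(\epsilon)$.

**(R1)** The operator $\delta G$ maps $\mathcal H_n$ into $\mathcal E_n$, and $\delta G-\delta G_0$ maps it into $\mathcal E_{n+1}$. At large $r$ this follows from (2.7) and (2.8).

**(R2)** A monomial of $N$ with factors in $\mathcal H_{n_1},\mathcal H_{n_2},\dots$ lies in $\mathcal E_{n_1+n_2+\cdots}$.

**(R3)** Changing $w$ by $O(\epsilon^k)$ changes $E(h)$ and $\delta G(h)$ by elements of $\mathcal E_{k+2}$. Indeed, $w$ enters only through $\epsilon w\partial_\sigma$, and (2.8) again controls the first term of $\delta G$ in (2.7).

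**(R4)** If $E\in\mathcal E_n$, then $\operatorname{div}E\in\mathcal D_{n+1}$ off $\gamma$. To see this, multiply the exact Bianchi identity by the fifth power of the determinant ratio. It then expresses $\operatorname{div}E$ as a sum of terms linear in $E$, each with one derivative and at least one factor $h$.

## 3. Gauge problem and statement of the result

The interval $0\le\sigma\le\sigma_+$ lasts for a time of order $1/\epsilon$. A term proportional to the elapsed time would therefore lose a full power of $\epsilon$. The Burke problem is solved if the $n$th term of the expansion lies in $\mathcal H_n$ for every $n$.

The system must be prepared in some way. We switch the particle on during $\sigma_-<\sigma<0$, and we impose no field equation in $r<R$ during that interval. The equations are imposed on
$$
U=\{0\le\sigma\le\sigma_+\}\cup\{r\ge R,\ \sigma\le\sigma_+\}.
$$
The metric is exactly Schwarzschild before $\sigma_-$, so no radiation comes in from past null infinity.

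**Theorem.** *Let $\Omega(\sigma)$ solve (2.3). There are $h^{(n)}\in\mathcal H_n$ and $w^{(n)}=O(\epsilon^n)$, $n\ge1$, with the following property. For every $N\ge1$, put*
$$
h=\sum_{n=1}^Nh^{(n)},\qquad w=1+\sum_{n=1}^{N-1}w^{(n)} .
$$
*Then $E(h)\in\mathcal E_{N+2}$ on $U\setminus\gamma$. For $\sigma\ge0$ we also have $\delta G(h)-8\pi\epsilon T\in\mathcal E_2$ as a distribution.*

Set $\rho=1$ outside the tube and fix $\eta>0$. In the part of $U$ where $\rho\ge\epsilon^{1-\eta}$, the tensor $g+h$ is Lorentzian for small $\epsilon$, and the theorem gives
$$
|h^{(n)}|\le C\,\frac{\epsilon^{n-\delta}}{\rho^{\,n+\delta}\,r^{1-\delta}},\qquad
|G(g+h)|\le C\,\frac{\epsilon^{N+2-\delta}}{\rho^{\,N+4+\delta}\,r^{2-\delta}} . \tag{3.1}
$$
The singularity $\epsilon^n\rho^{-n}$ is that of a body whose size is of order $\epsilon$ [10,16]. The classes are nested, so $h^{(n)}$ also contains terms of order $n+1$.

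## 4. Gauge condition and the linear metric perturbation

We first replace the assumption on the Green function by an estimate. We call $F\in\mathcal E_n$ *quiet* if, for $X=\partial_\tau,\partial_\varphi$,
$$
F^{\rm ax}=O(\epsilon^nr^{-3})+O(\epsilon^{n+1}r^{-2})\ \text{ in } r\ge R,\qquad \Phi_X[F](R)=O(\epsilon^{n+1}). \tag{4.1}
$$
Here the flux through a sphere is
$$
\Phi_X[F](r)=\oint F^r{}_\nu X^\nu\,r^2\sin\theta\,d\theta\,d\varphi .
$$

**Proposition 1.** *Let $w=1+O(\epsilon)$, $F\in\mathcal E_n$ and $\operatorname{div}F\in\mathcal D_{n+1}$. There are $k'\in\mathcal H_n$ and a smooth axisymmetric $k''\in\mathcal H_{n-1}$ such that*
$$
\delta G(k'+k'')-F\in\mathcal E_{n+1}.
$$
*If $F$ is quiet, then $k''\in\mathcal H_n$.*

The rest of this section proves the proposition.

### Resolvent estimates

Let $H^{s,\ell}$ consist of the tensors on $r\ge1$ whose derivatives by $r\partial_r$ and rotations, up to order $s$, lie in $r^{-\ell}L^2(r^2\sin\theta\,dr\,d\theta\,d\varphi)$. Put $\hat L(\omega)=e^{i\omega\tau}Le^{-i\omega\tau}$. For $-\frac32<\ell<-\frac12$ and large $s$, we use the following results of Ref. [4] (Theorems 4.3 and 7.1, Proposition 9.1, and §1.1).

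**(H1)** For $\operatorname{Im}\omega\ge0$ and $\omega\ne0$, the operator $\hat L(\omega)$ has a bounded inverse $H^{s,\ell+1}\to H^{s,\ell}$. If $\operatorname{Im}\omega$ is bounded and $\omega$ stays away from zero, the norm of the inverse is bounded by a power of $|\omega|$.

**(H2)** For $|\omega|\le1$ and $\operatorname{Im}\omega\ge0$,
$$
\|u\|_{s,\ell}\le C\big(\|\hat L(\omega)u\|_{s,\ell+2}+\|u\|_{s-1,\ell-1}\big).
$$
The kernel of $\hat L(0)$ in $H^{s,\ell}$ is seven-dimensional and consists of $l=0$ and $l=1$ tensors.

**(H3)** The wave operator on one-forms has no nonzero mode in $H^{s,\ell}$ with real $\omega\ne0$.

**(H4)** For a source of compact support in $\tau$ that decays faster than $r^{-2}$, the retarded solution is the inverse Fourier transform of $\hat L(\omega)^{-1}\hat F(\omega)$ along a line with $\operatorname{Im}\omega$ large. By (H1), the line can be moved to any $\operatorname{Im}\omega>0$.

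The time function in Ref. [4] differs from ours by a bounded function that is constant near both ends. This changes only the powers of $|\omega|$. Letting $\ell\uparrow-\frac12$, Sobolev embedding identifies the three weights $\ell,\ell+1,\ell+2$ with our falloffs $r^{-1},r^{-2},r^{-3}$.

On tensors with $l\ge2$, the last term in (H2) can be dropped. Otherwise there would be unit vectors $u_i$ and frequencies $\omega_i\to\omega$ with $\hat L(\omega_i)u_i\to0$. Since $H^{s,\ell}\subset H^{s-1,\ell-1}$ is compact, a weak limit would be a nonzero element of the kernel with $l\ge2$. Combining this with (H1), we have for some $s'$
$$
\|\hat L(\omega)^{-1}u\|_{s,\ell}\le C(1+|\omega|)^{s'}\|u\|_{s,\ell+2},\qquad l\ge2,\quad 0<\operatorname{Im}\omega\le1. \tag{4.2}
$$

### Removing the singularity

In the tube, $L_0$ and $\frac12\Box_0$ are elliptic operators in $y$. Let $Q$ and $Q_1$ be classical pseudodifferential operators of order $-2$, with kernels supported in the tube, that invert them near $\gamma$ modulo smoothing operators. We take them smooth in $\Omega$. By averaging, we make them commute with equatorial reflection and with $(\tau,\varphi-\psi)\to(-\tau,-(\varphi-\psi))$, which is an isometry of the frozen problem in the tube.

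The identity $\operatorname{div}L=-\frac12\Box Z$ gives $Z_0Q=-Q_1\operatorname{div}_0$ near $\gamma$, modulo smoothing operators. Hence
$$
S=1-\delta G_0\,Q-\Lambda_0Q_1\operatorname{div}_0
$$
is smoothing near $\gamma$, and
$$
\operatorname{div}_0S=(1-\tfrac12\Box_0Q_1)\operatorname{div}_0 . \tag{4.3}
$$

The puncture $QF$ lies in $\mathcal H_n$. In the tube, $\operatorname{div}_0F$ is of class $\mathcal D_{n+1}$. Therefore
$$
\delta G(QF)-F+SF\in\mathcal E_{n+1}.
$$
The remaining source $SF$ is smooth, is $O(\epsilon^nr^{-2})$, and equals $F$ outside the tube. By (4.3), $\operatorname{div}SF=O(\epsilon^{n+1}r^{-3})$.

### Making the source conserved

In advanced or retarded coordinates ($\zeta=\mp1$), consider the symmetric tensor whose only nonzero components are $B^{rr}=a$, $B^{rA}=b^A$, and an angular block equal to $\lambda$ times the inverse metric of the sphere of radius $r$. With a stroke for the derivative on the unit sphere, its divergence $D$ is
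$$
D^\tau=\frac{2\zeta\lambda}{r},\qquad
D^A=\frac{\partial_r(r^4b^A)}{r^4}+\frac{\lambda^{|A}}{r^2},\qquad
D^r=\frac{\partial_r(r^2a)}{r^2}+b^A{}_{|A}-\frac{2f\lambda}{r}. \tag{4.4}
$$
Given $D$, these equations determine $\lambda$, $b^A$ and $a$ in turn.

We split $D$ into parts supported in $r\le R+1$ and in $r\ge R$. We integrate the first part inward in advanced coordinates, and the second outward in retarded coordinates. This defines an operator $B$ with $\operatorname{div}BD=D$.

The operator $B$ commutes with time translations and rotations, and it uses only present or earlier values of $D$. By (4.4), it maps $O(\epsilon^kr^{-3})$ into $O(\epsilon^kr^{-2})$. We use $B$ on axisymmetric fields, and its frozen version $B_0$ on general fields.

### Oscillating part

The vector $D=\operatorname{div}_0(SF)^{\rm osc}$ is $O(\epsilon^{n+1}r^{-2})$. Put $Y=-(\Omega\partial_\varphi)^{-1}D$, and let $F_1$ be
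$$
\partial_\tau\otimes Y+Y\otimes\partial_\tau-Y^\tau\,\partial_\tau\otimes\partial_\tau
$$
cut off to large $r$. There $F_1^{\tau\nu}=Y^\nu$, so (2.7) gives $D-\operatorname{div}_0F_1=O(\epsilon^{n+1}r^{-3})$. Thus
$$
F_2=F_1+B_0(D-\operatorname{div}_0F_1)
$$
lies in $\mathcal E_{n+1}$, and $(SF)^{\rm osc}-F_2$ is exactly conserved in the frozen sense.

Its azimuthal mode $m$ has frequency $m\Omega\ne0$. We define
$$
k^{\rm osc}=\sum_{m\ne0}\hat L(m\Omega)^{-1}\big((SF)^{\rm osc}-F_2\big)_m . \tag{4.5}
$$
The source modes decay faster than any power of $m$, so the sum converges by (H1). Derivatives in $\sigma$ are controlled by the resolvent identity, because (2.6) shows that $\partial_\omega\hat L$ maps $H^{s+1,\ell}$ into $H^{s,\ell+1}$. Hence $k^{\rm osc}=O(\epsilon^nr^{-1})$.

Conservation gives $\Box_0Z_0(k^{\rm osc})=0$, so $Z_0(k^{\rm osc})=0$ by (H3). By (2.7), the components $\bar k^{\tau\nu}$ of this field are then $O(\epsilon^nr^{-2})$, which gives (2.8). So $k'=QF+k^{\rm osc}$ lies in $\mathcal H_n$, and (R1) gives $\delta G(k^{\rm osc})-(SF)^{\rm osc}\in\mathcal E_{n+1}$.

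### Axisymmetric part

Here we do not freeze the operator. The source
$$
J=(SF)^{\rm ax}-B\operatorname{div}(SF)^{\rm ax}
$$
is exactly conserved and differs from $(SF)^{\rm ax}$ by an element of $\mathcal E_{n+1}$. Put $n'=n$ if $F$ is quiet, and $n'=n-1$ otherwise. In both cases
$$
J=O(\epsilon^{n'}r^{-3})+O(\epsilon^{n'+1}r^{-2}),\qquad \Phi_X[J](R)=O(\epsilon^{n'+1}). \tag{4.6}
$$
We also have
$$
J^{\tau\nu}=O(\epsilon^{n'}r^{-3}). \tag{4.7}
$$
For $r\le1/\epsilon$ this is contained in (4.6). For $r\ge1/\epsilon$ it follows by integrating $\epsilon w\partial_\sigma J^{\tau\nu}=r^{-1}\mathcal OJ$ from $\sigma_-$.

We now solve $\delta G(k'')=J$ exactly, with $k''\in\mathcal H_{n'}$. Axisymmetry and reflection symmetry leave three sectors: $l\ge2$, $l=0$, and odd-parity $l=1$.

*The sector $l\ge2$.* We use the Lorenz gauge. Write $J=J_1+J_2$ as in (4.6), with $J_2=O(\epsilon^{n'+1}r^{-2})$ supported in $r\ge R$. Define, on nonrotating Cartesian components,
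$$
\bar k_2=\frac1r\int_{-\infty}^\tau d\tau'\int_R^r r'J_2\,dr'=O(\epsilon^{n'}r^{-1}). \tag{4.8}
$$
This term carries the memory. By (2.6), the remainder $J_3=J-Lk_2$ is $O(\epsilon^{n'}r^{-3})$.

Extend $J_3$ beyond $\sigma_+$ with compact support and the same bounds. Let $k_3$ be the retarded solution of $Lk_3=J_3$. Each $\partial_\tau$ acting on $J_3$ gains a factor $\epsilon$. Plancherel's theorem on $\operatorname{Im}\omega=\epsilon$ and (4.2) give
$$
\|e^{-\epsilon\tau}\partial_\tau^jk_3\|_{L^2_\tau H^{s,\ell}}\le C\epsilon^{\,n'+j-1/2-\delta}
$$
for all $j$. Sobolev embedding in the variable $\epsilon\tau$ then gives $k_3=O(\epsilon^{n'}r^{-1})$.

The sum $k_2+k_3$ solves $Lk=J$ and vanishes in the past. Its gauge vector satisfies $\Box Z=0$ for $\sigma\le\sigma_+$, so $Z=0$ there by causality. Thus $\delta G(k)=J$, and (2.8) follows from $Z=0$ and (2.7).

*The sector $l=0$.* We leave the Lorenz gauge, which has growing modes here. Let $k$ be the first variation of (2.1) under $f\to f-2\,\delta M/r$ and $d\tau\to(1+\beta)\,d\tau$. The spherically symmetric field equations are
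$$
\partial_\tau\delta M=\tfrac12r^2J^r{}_\tau,\qquad
\partial_r\delta M=-\tfrac12r^2J^\tau{}_\tau,\qquad
\frac2r\,\partial_r\beta=J_{rr}+K(\delta M). \tag{4.9}
$$
Here $K$ is a first-order linear operator with smooth stationary coefficients supported in $3\le r\le R$. It vanishes outside this range because (2.1) has the Eddington–Finkelstein form there.

The first two equations are compatible because $J$ is conserved. Integrating in time at $r=R$ gives $\delta M=O(\epsilon^{n'})$ there, by (4.6). Integrating in $r$ then gives the same bound everywhere, by (4.7).

For $r\ge R$ we have $J_{rr}=J^{\tau\tau}$. The solution with $\beta\to0$ at infinity is therefore $O(\epsilon^{n'}r^{-1})$. Equations (4.9) fix the whole $(\tau,r)$ block of $\delta G(k)-J$ to be zero, and the radial Bianchi identity then makes its angular block zero.

*The odd sector $l=1$.* Put $k=2r^2A\sin^2\theta\,d\tau\,d\varphi$ and $q=r^4\partial_rA$. The field equations are
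$$
\sin^2\theta\,\partial_rq=2r^2J^\tau{}_\varphi,\qquad
\sin^2\theta\,\partial_\tau q=-2r^2J^r{}_\varphi . \tag{4.10}
$$
The same two integrations give $q=O(\epsilon^{n'}r)$. Taking $A=-\int_r^\infty q\,r^{-4}dr$ gives $k=O(\epsilon^{n'}r^{-1})$.

In both low sectors $\bar k^{\tau\nu}=0$ for $r\ge R$, so (2.8) holds. This proves Proposition 1. $\square$

We record one property of the construction. If $F=8\pi a(\sigma)T$, then $\operatorname{div}_0F=0$ and $F_2=0$. The oscillating part of $k'$ is then exactly $a(\sigma)H$, where $H(\Omega)$ is the outgoing solution of $\delta G_0H=8\pi T^{\rm osc}$ that the construction gives.

## 5. Equation of motion

### Flux identities

Let $\Delta$ denote the value at $r_2$ minus the value at $r_1$. For $X=\partial_\tau,\partial_\varphi$, Gauss's theorem on the shell between these spheres gives
$$
\Delta\Phi_X[F]=\int X\cdot\operatorname{div}F\,dV-\epsilon w\,\partial_\sigma\int F^\tau{}_\nu X^\nu\,dV . \tag{5.1}
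$$

We also use the exact flux and its expansion,
$$
\Psi_X(h)=\oint\sqrt{-\det(g+h)}\;G^r{}_\nu(g+h)X^\nu\,d\theta\,d\varphi
=\Phi_X[\delta G(h)]+\Psi^{(2)}_X(h,h)+\cdots . \tag{5.2}
$$
Here $\Psi^{(2)}_X$ is the frozen quadratic term, viewed as a symmetric bilinear form. The omitted terms are at least cubic, or are quadratic and contain $\epsilon w\partial_\sigma$. Wherever $E(h)=O(\epsilon^n)$, we have $\Phi_X[E]=\Psi_X+O(\epsilon^{n+1})$.

Suppose that $X$ is a Killing vector of a frozen metric $g+h$. By Komar's identity, the integrand of (5.2) is then $\partial_\nu(\sqrt{-\det(g+h)}\,\nabla^rX^\nu)$ with $\nu\ne r$, and its integral vanishes. This applies to $\xi$ for every frozen metric, and to $\partial_\tau$ and $\partial_\varphi$ separately for an axisymmetric one. Cross terms between axisymmetric and oscillating fields vanish on integration over $\varphi$. Hence
$$
\Psi^{(2)}_\tau+\Omega\Psi^{(2)}_\varphi=0,\qquad
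\Psi^{(2)}_X(h,k)=0\ \text{ whenever } k \text{ is axisymmetric}. \tag{5.3}
$$

For the vacuum field $H$, the quantity $\Psi^{(2)}_X(H,H)$ is gauge invariant and is constant in $r$ on each side of the orbit. At infinity and at the horizon it is $-8\pi$ times the standard outward gravitational-wave flux [17]. Thus
$$
\Delta\Psi^{(2)}_X(H,H)=-8\pi\Gamma_X . \tag{5.4}
$$

### Extension across the worldline

Proposition 1 needs a source that is nearly conserved as a distribution. We now show that the balance of energy and angular momentum is the only obstruction.

**Proposition 2.** *Let $n\ge2$ and $h\in\mathcal H_1$. On an interval of $\sigma$, suppose that $E(h)\in\mathcal E_n$ and $\Delta\Phi_X[E]=O(\epsilon^{n+1})$ for $X=\partial_\tau,\partial_\varphi$. If $n=2$, suppose also that*
$$
h-h_*\in\mathcal H_2,\qquad h_*=8\pi\epsilon\,QT+k, \tag{5.5}
$$
*where $k$ is smooth and $O(\epsilon)$, and $\delta G_0(h_*)-8\pi\epsilon T$ is smooth and $O(\epsilon^2)$ in the tube. Then $E$ has an extension $\tilde E\in\mathcal E_n$ with $\operatorname{div}\tilde E\in\mathcal D_{n+1}$.*

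*Proof.* Take any extension $\tilde E$. By (R4), $\operatorname{div}\tilde E$ equals an element of $\mathcal D_{n+1}$ plus a term
$$
W=\sum_\alpha W_\alpha(\sigma)\,\partial^\alpha\delta^3(y)\in\mathcal D_n .
$$
Let $\kappa$ be a cutoff equal to 1 near $y=0$. Testing $W$ against $y^\alpha\kappa(y)$ gives $W_\alpha=O(\epsilon^n)$. Testing it against $y^\alpha\kappa(y/\epsilon)$ gives $W_\alpha=O(\epsilon^{|\alpha|})$. The terms with $|\alpha|>n$ therefore belong to $\mathcal D_{n+1}$, and we drop them.

We want to cancel $W$ by $\operatorname{div}_0t$, where $t=O(\epsilon^n)$ is supported on $\gamma$ and has at most $n-1$ derivatives. This is a finite-dimensional linear problem. By duality, it is solvable exactly when $W$ annihilates the space
$$
K_n=\{X:\ [X,\xi]=0,\ \mathcal L_Xg=O(\rho^n)\}\big/\,O(\rho^{n+1})
$$
of reflection-symmetric vector fields.

To find $K_n$, put $V=g(\xi,\xi)$. On $\gamma$ we have $dV=0$ and $\partial_r^2V=6\Omega^2$. For $X\in K_n$,
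$$
X(V)=(\mathcal L_Xg)(\xi,\xi)=O(\rho^n).
$$
It follows that $X^r=0$ on $\gamma$. After subtracting multiples of $\partial_\tau$ and $\partial_\varphi$, the field $X$ vanishes on $\gamma$. There $\nabla X$ is antisymmetric and annihilates $\xi$, so by reflection symmetry it is a rotation of the orbital plane in the rest frame.

If this rotation is zero, then $X=O(\rho^{n+1})$. This follows by induction from the identity that expresses $\nabla\nabla X$ through the curvature and $\nabla\mathcal L_Xg$.

For $n\ge3$ the rotation must be zero. It would have to preserve the Hessian of $V$, which is nonzero in the radial direction and zero in the azimuthal one. For $n=2$ the rotation is realized by the corresponding field $X_\perp$ of Fermi coordinates. Thus $K_n$ is spanned by $\partial_\tau$ and $\partial_\varphi$, together with $X_\perp$ when $n=2$. Its dimension does not depend on $\Omega$, so the solution $t$ can be chosen smooth in $\sigma$.

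It suffices that the pairings of $W$ with $K_n$ be $O(\epsilon^{n+1})$, since such a remainder can be moved into $\mathcal D_{n+1}$. For $\partial_\tau$ and $\partial_\varphi$, this follows from (5.1) and the hypothesis.

It remains to treat the torque $W(X_\perp)$ for $n=2$. Let $X$ be $X_\perp$ cut off inside the tube. Let $E_*$ be the frozen quadratic term of $N(h_*)$ plus the term of $\delta G(h_*)$ that is of first order in $\epsilon w\partial_\sigma$. Off $\gamma$ we have $E=\delta G_0(h)+E_*$ modulo $\mathcal E_3$.

The distribution $\delta G_0(h)$ is conserved, so it pairs to zero with $\mathcal L_Xg$. Since $\mathcal L_Xg=O(\rho^2)$, so does $T$. By the same scaling test as for $W$, terms of $\mathcal E_2$ supported on $\gamma$ contribute only $O(\epsilon^3)$. Hence
$$
W(X)=-\tfrac12\int E_*\cdot\mathcal L_Xg\,dV+O(\epsilon^3),
$$
and the integral converges.

Off $\gamma$ we have $\delta G_0(h_*)=O(\epsilon^2)$. The expanded Bianchi identity therefore bounds $\operatorname{div}_0E_*$ by $C\epsilon^{3-\delta}\rho^{-2}$. Integrating by parts, $W(X)$ equals, up to $O(\epsilon^3)$, the limit of the flux of $E_*\cdot X$ through a small sphere $\rho=\text{const}$.

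The part of $E_*$ that is quadratic in $QT$ has zero flux. It is even under $(\tau,\varphi-\psi)\to(-\tau,-(\varphi-\psi))$, whereas $X$ is odd.

The rest of $E_*$ is a term homogeneous of degree $-3$, plus terms bounded by $C\rho^{-2-\delta}$ that do not contribute in the limit. The homogeneous term involves only the Coulomb part of $QT$, the value of $k$ on $\gamma$, and the radial drift velocity of $\gamma$.

Now the Coulomb field solves the linearized vacuum equation for every constant metric and every constant velocity. Vary the metric by $k|_\gamma$ and the velocity by the drift. The varied equation shows that the homogeneous term equals $-\delta G_{\rm flat}(H')$, with $H'$ stationary and homogeneous of degree $-1$. This is a conserved distribution, so its torque vanishes. Thus $W(X_\perp)=O(\epsilon^3)$, and $\tilde E-t$ is the required extension. $\square$

## 6. Adiabatic expansion and the Burke problem

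We now prove the theorem. Choose increasing sequences $\sigma_j\in(\sigma_-,0)$ and $R_j\in(r_2,R)$, and put
$$
U_j=\{\sigma\ge\sigma_j\}\cup\{r\ge R_j\}\supset U .
$$
Each step below replaces $U_j$ by $U_{j+1}$. We say that $(h,w)$ is *balanced at order $n$* if $E\in\mathcal E_n$ on $U_j$ and $\Delta\Phi_X[E]=O(\epsilon^{n+1})$ for $\sigma\ge\sigma_j$.

### First order

Set $w=1$. Take a cutoff $\chi_0(\sigma)$ that vanishes near $\sigma_-$ and equals 1 for $\sigma\ge\sigma_1$. The source $8\pi\epsilon\chi_0T$ is quiet at order 1, and its divergence lies in $\mathcal D_2$. Proposition 1 gives $h\in\mathcal H_1$, and (R2) gives $E\in\mathcal E_2$. For $\sigma\ge\sigma_1$ we have
$$
\delta G(h)-8\pi\epsilon T\in\mathcal E_2,\qquad h^{\rm osc}=\epsilon H+O(\epsilon^2)\ \text{ at } r=r_1,r_2 . \tag{6.1}
$$
The field also has the form (5.5), by construction. Equations (5.1)–(5.4) give
$$
\Delta\Phi_X[E]=-8\pi\epsilon^2\Big(\frac{dp_X}{d\sigma}+\Gamma_X\Big)+O(\epsilon^3).
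$$
By (2.3), the solution is balanced at order 2.

Every later correction to $h$ either lies in $\mathcal H_2$, or is smooth and axisymmetric with $\delta G\in\mathcal E_2$. Every later correction to $w$ is $O(\epsilon)$. Therefore (5.5) and (6.1) continue to hold.

### Gaining one order

Suppose that $(h,w)$ is balanced at order $n$, and take $\tilde E$ from Proposition 2.

We first cut off the preparation interval. Let
$$
\chi=1-(1-\chi_1(\sigma))\,\chi_2(r),
$$
where $\chi_1$ rises from 0 to 1 on $(\sigma_j,\sigma_{j+1})$ and $\chi_2$ falls from 1 to 0 on $(R_j,R_{j+1})$. Define
$$
F=-\chi\tilde E+B_0\big(\tilde E^{r\nu}\partial_r\chi\big).
$$
The argument of $B_0$ is smooth and is integrated inward only, so $F=-E$ on $U_{j+1}\setminus\gamma$. Derivatives of $\chi_1$ come with a factor $\epsilon$ and have bounded support in $r$. Hence $F\in\mathcal E_n$ and $\operatorname{div}F\in\mathcal D_{n+1}$.

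Add to $h$ the field $k=k'+k''$ of Proposition 1. Then $E+\delta G(k)\in\mathcal E_{n+1}$ on $U_{j+1}$. By (R2), the new error is, modulo $\mathcal E_{n+1}$,
$$
E'=2N^{(2)}(h,k'')+N^{(2)}(k'',k''), \tag{6.2}
$$
where $N^{(2)}$ is the quadratic part of $N$. Since $k''$ lies only in $\mathcal H_{n-1}$, this error is still of order $n$. However, it has two better properties.

First, its axisymmetric part at large $r$ contains only axisymmetric factors. By (2.6), each derivative of such a factor gains $\epsilon+r^{-1}$. Thus
$$
E'^{\,\rm ax}=O(\epsilon^nr^{-4})+O(\epsilon^{n+1}r^{-2}).
$$

Second, its fluxes are small. Equation (5.2) gives
$$
\Psi_X(h+k)=\Psi_X(h)+\Phi_X[\delta G(k)]+2\Psi^{(2)}_X(h,k'')+\Psi^{(2)}_X(k'',k'')+O(\epsilon^{n+1}).
$$
The first two terms cancel up to $O(\epsilon^{n+1})$, and the next two vanish by (5.3). This holds at $r=R$ for all $\sigma$, and at $r_1$ and $r_2$ for $\sigma\ge\sigma_{j+1}$.

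The new solution is therefore balanced at order $n$, and its error is quiet. We repeat the step once. This time $k''\in\mathcal H_n$, so (6.2) lies in $\mathcal E_{n+1}$. The two steps together change $h$ by an element of $\mathcal H_{n-1}$, and they leave an error in $\mathcal E_{n+1}$.

### Restoring the balance

Suppose that $n\ge3$ and $E\in\mathcal E_n$ on $U_j$. Write
$$
\Delta\Phi_X[E]=8\pi\epsilon^n\,s_X(\sigma),\qquad s_X=O(1).
$$
We change $w$ by $\epsilon^{n-2}b(\sigma)$. We also add to $h$ the field $k\in\mathcal H_{n-1}$ that Proposition 1 gives for the quiet source $8\pi\epsilon^{n-1}a(\sigma)T$. Here $a$ and $b$ are $O(1)$ and vanish for $\sigma\le\sigma_j$. By (R2) and (R3), the error remains in $\mathcal E_n$.

Modulo $O(\epsilon^{n+1})$, there are three contributions to the change in $\Delta\Phi_X[E]$:

- By (5.1) and (6.1), the change in $w$ contributes $-8\pi\epsilon^n\,b\,dp_X/d\sigma$.
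- By (5.1), the linear term in $k$ contributes $-8\pi\epsilon^n\,d(ap_X)/d\sigma$.
- By (5.3), (5.4) and $k^{\rm osc}=\epsilon^{n-1}aH$, the cross term contributes $-16\pi\epsilon^n\,a\,\Gamma_X$.

The term quadratic in $k$ is negligible because $2n-2\ge n+1$. Using (2.3), the balance condition becomes
$$
\frac{da}{d\sigma}\,p_X+(a-b)\,\Gamma_X=s_X . \tag{6.3}
$$
Since $\Gamma_\tau+\Omega\Gamma_\varphi=0$, its solution is
$$
\frac{da}{d\sigma}=\frac{s_\tau+\Omega s_\varphi}{p_\tau+\Omega p_\varphi},\qquad
b=a+\frac{p_\varphi\,da/d\sigma-s_\varphi}{\Gamma_\varphi}. \tag{6.4}
$$
Neither denominator vanishes, and the integration is over a bounded interval of $\sigma$. Hence $a$ and $b$ are $O(1)$. We use (6.4) for $\sigma\ge\sigma_{j+1}$ and cut both functions off before that. The solution is then balanced at order $n$.

### Conclusion of the proof

We start from the first-order solution, which is balanced at order 2, and gain one order. For each $n\ge3$ we then restore the balance and gain one order.

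Stage $n$ changes $h$ by an element of $\mathcal H_{n-1}$ and leaves an error in $\mathcal E_{n+1}$. For $n\ge3$ it also changes $w$ by $O(\epsilon^{n-2})$. Let $h^{(1)}$ be the field after stage 2. Let $h^{(n)}$ and $w^{(n-1)}$ be the changes made at stage $n+1$, for $n\ge2$. These have all the properties stated in §3, and the last assertion of the theorem is (6.1). $\square$

## 7. Summary and discussion

We have solved the Burke problem at every order for a quasicircular inspiral into a Schwarzschild black hole. No assumption on the growth of the Green function is needed. The phase follows from (2.4),
$$
\psi=\frac1\epsilon\int\frac{\Omega(\sigma)}{w(\sigma)}\,d\sigma ,
$$
and $w^{(n)}$ changes it by $O(\epsilon^{n-1})$. Each post-adiabatic correction is obtained from the quadrature (6.4).

Apart from the punctures, the gauge is Lorenz for the oscillating modes and for the axisymmetric modes with $l\ge2$. The two remaining modes are treated in the gauges of (4.9) and (4.10).

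The ordering differs from that of Ref. [1] in one essential way. An axisymmetric source of order $n$ produces a field of order $n-1$, through the mass and spin of the black hole and through the memory (4.8). Repeated losses of this kind would destroy the expansion. They do not occur, because the error that this field creates is quiet, by Komar's identity and by the extra decay of slowly varying derivatives.

The result has the following limits.

- The metrics solve the Einstein equation to any prescribed order. We have not shown that the series converges or that an exact solution lies nearby.
- The construction is the outer expansion of a compact body. In Proposition 2 one may add to $t$ any conserved term of the same size and number of derivatives, and the proof is unchanged. This freedom includes the spin and the higher multipoles. The radial self-force is represented by a mass dipole in $t$, and a torque at $n\ge3$ is balanced by a quadrupole. We have not determined which choice describes a small black hole.
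- The solution depends on its preparation, as the memory requires, and we make no claim of uniqueness.
- We use circular orbits outside $r_0=6M$ and a nonrotating background. For eccentric orbits the mode frequencies can approach zero, and (4.5) would have to be modified.
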